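# Real-analytic strictly convex billiards with positive metric entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth planar billiard table with positive curvature is a $C^\infty$ limit of real-analytic tables whose billiard maps have positive entropy with respect to the Liouville measure. In particular, such tables exist arbitrarily close to the disc.

## 1. Introduction

A *table* is a bounded convex planar domain whose boundary is $C^\infty$ and has positive curvature. We identify it with its support function $h\in C^\infty(\mathbb T)$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $h+h''>0$. The billiard map $T_h$ preserves the Liouville area, and *metric entropy* always refers to this measure.

**Theorem 1.** *Every $C^\infty$ neighbourhood of every table contains a real-analytic table whose billiard map has a positive Lyapunov exponent on a set of positive area, and hence positive metric entropy.*

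By Lazutkin's theorem [La], these tables also have invariant curves filling a set of positive area. So quasi-periodic and chaotic motion coexist, each with positive probability.

### Previous results

The classical convex billiards with positive metric entropy are Bunimovich's stadium [Bu] and its generalizations [Wo, Do]. They have flat sides and are not $C^2$. Asymmetric lemons are strictly convex and hyperbolic [BZZ, JZ], and Fan and Hasselblatt [FH] recently proved that suitable ones are Bernoulli. Lemons have two corners, and [FH] asks whether corners can be avoided. For ergodicity alone a Baire argument gives strictly convex $C^1$ examples [Tr, Theorem 4.4], but it gives no positive exponents.

Gutkin [Gu, Problem 2] asks for (a) a strictly convex $C^1$ table and (b) a convex $C^2$ table with positive metric entropy. To my knowledge neither was known, and the smooth strictly convex case is recorded as open in [A1]. Theorem 1 solves both problems, with analytic boundary and near any given table.

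For smooth tables, positive *topological* entropy is known to be generic (see [BDL, A2]), but this does not give chaos of positive measure. Outside billiards, Berger and Turaev [BT] obtained positive metric entropy by $C^\infty$-small perturbations of area-preserving maps with a non-hyperbolic periodic point. There are recent results for smooth metrics near the round sphere [A3] and for the standard map at large parameters (see [Sl] and the OpenAI preprint discussed there).

### The realization theorem

Below, a *circle* is a smooth embedded closed curve, and *symplectic* means preserving $dX\wedge dY$. We deduce Theorem 1 from the following result.

**Theorem 2.** *Let $F_0$ be a symplectic diffeomorphism of $\mathbb R^2$. Let $\Lambda$ be a finite union of disjoint $F_0$-invariant circles in the interior of a closed disc $\mathbb D$. Given a table $h_0$, an integer $\ell$ and $\varepsilon>0$, there are a real-analytic table $h$ with $\|h-h_0\|_{C^\ell}<\varepsilon$, an integer $N\ge1$, and a smooth chart $\Theta$ of its phase space with constant Jacobian, such that:*

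1. *$F=\Theta^{-1}T_h^N\Theta$ is defined on $\mathbb D$ and is $\varepsilon$-close to $F_0$ in $C^\ell$;*
2. *each circle of $\Lambda$ is $\varepsilon$-close in $C^\ell$ to an $F$-invariant circle.*

No assumption is made on the dynamics along the circles. In the application they consist of saddle connections.

The overall plan follows Berger and Turaev: approximate a model map by rescaling near a flat homoclinic tangency (see also [GST]), then repair the boundary of its chaotic region. Callis [Ca] earlier used homoclinic tangencies of finite order in billiards. The new steps here are:

- realizing the rescaling with perturbations of the boundary alone (§§3–4);
- making arbitrary circles exactly invariant with finitely many mirrors (§§5–6);
- keeping this invariance while making the whole boundary analytic (§7).

The chaotic set we construct has small area. We make no claim about generic tables or about density in the analytic topology.

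### Results used

Besides the stable manifold theorem and Pesin's entropy formula [Pe], we use the following.

**(A)** [KZ, Theorem 1.1 and its proof]. Every table is a $C^\infty$ limit of tables with the following property. For some $q\ge3$ the boundary has a smooth regular parametrization by $x\in\mathbb R/q\mathbb Z$ such that every polygon with vertices $x,x+1,\dots,x+q-1$ is a billiard orbit.

**(B)** (Birkhoff–Sternberg normal form [St, BLW].) Near a hyperbolic fixed point with multipliers $\lambda^{\pm1}$, $0<\lambda<1$, a smooth symplectic surface map has the form
$$(\xi,\zeta)\mapsto\big(\xi\,\mu(\xi\zeta),\ \zeta/\mu(\xi\zeta)\big),\qquad \mu(0)=\lambda,$$
in suitable smooth symplectic coordinates.

**(C)** [Tu, BT2]. Every symplectic diffeomorphism of $\mathbb R^2$ is a $C^\infty$ limit, on compact sets, of compositions of shears $(X,Y+f(X))$ and $(X+f(Y),Y)$.

**(D)** (Nash–Moser [Ha, II.2, II.3.1.1, III.1.1.3].) Products, composition and inversion of smooth maps on compact domains are smooth tame operations. If a smooth tame family of linear maps has a continuous tame family of inverses, that family is smooth tame. A smooth tame map between tame spaces whose derivative has a smooth tame family of right inverses is locally surjective.

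## 2. Preliminaries

### Coordinates

We use the coordinates of [BM]. The pair $(\varphi,p)$ denotes the line $\{z:\langle z,e^{i\varphi}\rangle=p\}$, directed by $ie^{i\varphi}$. Consider a reflection with angle $\delta\in(0,\pi)$ at the boundary point with outer normal $e^{i\psi}$. The incoming ($-$) and outgoing ($+$) lines are
$$\iota_h^\pm(\psi,\delta)=\big(\psi\pm\delta,\ h(\psi)\cos\delta\pm h'(\psi)\sin\delta\big).\tag{1}$$
Thus $T_h=\iota_h^+\circ(\iota_h^-)^{-1}$. We call $\psi$ the *impact point* of the incoming line. Adding a function $u$ to $h$ does not affect lines whose impact point is outside $\operatorname{supp}u$.

From (1),
$$T_h^*(p\,d\varphi)-p\,d\varphi=d\big(2h(\psi)\sin\delta\big).\tag{2}$$
So $T_h$ preserves the Liouville form $\omega=d\varphi\wedge dp$, and it has a generating function that is linear in $h$. Differentiating in $h$ gives
$$T_h^{-1}T_{h+tu}=\mathrm{id}+t\,(-H_y,H_x)+O(t^2),\qquad H=2u(\psi)\sin\delta,\tag{3}$$
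in any coordinates with $\omega=dx\wedge dy$.

### The model map

The next lemma is a version of [BT, Proposition 2.1], which builds on examples of Katok and Przytycki. We recall the argument.

**Lemma 3.** *There are a symplectic diffeomorphism $F_0$ of $\mathbb R^2$ and a compact region $\mathcal I$, bounded by four $F_0$-invariant circles, with the following property. Suppose a symplectic embedding $F$ is sufficiently $C^3$-close to $F_0$ on a disc containing $\mathcal I$ in its interior, and has four invariant circles sufficiently $C^3$-close to those of $\partial\mathcal I$. Then $F$ has a positive Lyapunov exponent almost everywhere in the region they bound.*

*Proof.* The hyperbolic toral automorphism $A=\begin{pmatrix}5&2\\2&1\end{pmatrix}$ fixes the four fixed points of $-\mathrm{id}$. Blow each of them up to a boundary circle, with collar coordinates $(\rho,\vartheta)$, where $\sqrt{2\rho}\,e^{i\vartheta}$ is the flat coordinate. The area form is $d\rho\wedge d\vartheta$. Near the boundary, $A$ is the time-one map of a smooth Hamiltonian $\rho\,k(\vartheta)$.

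The quotient by $-\mathrm{id}$ is a sphere with four holes. By Moser's theorem on area forms it is symplectomorphic to a planar region $\mathcal I$. Extend the collar coordinates symplectically to small $\rho<0$ and cut off the Hamiltonians there. This extends the quotient map to the required $F_0$.

Given $F$, conjugate it by a diffeomorphism close to the identity so that it preserves $\mathcal I$. Then $F=F_0\Psi$, where $\Psi$ preserves $\mathcal I$ and is $C^2$-close to the identity. In a collar write $\Psi=(\bar\rho,\bar\vartheta)$. In orthonormal polar frames for the flat metric, $D\Psi$ has entries
$$\sqrt{\rho/\bar\rho}\;\partial_\rho\bar\rho,\qquad \frac{\partial_\vartheta\bar\rho}{2\sqrt{\rho\bar\rho}},\qquad 2\sqrt{\rho\bar\rho}\;\partial_\rho\bar\vartheta,\qquad \sqrt{\bar\rho/\rho}\;\partial_\vartheta\bar\vartheta .$$
Since $\bar\rho(0,\vartheta)=0$, these are uniformly close to $1,0,0,1$.

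Hence in flat charts $DF$ is uniformly close to $\pm A$ on the interior of $\mathcal I$. It therefore preserves and uniformly expands a constant cone field. Almost every orbit returns infinitely often to some compact subset of the interior, where the flat and Euclidean metrics are comparable. The lemma follows. ∎

**Theorem 2 implies Theorem 1.** Apply Theorem 2 to this $F_0$, with $\Lambda=\partial\mathcal I$ and $\ell\ge3$. By Lemma 3, $T_h^N$ has a positive exponent on a set of positive area, and so does $T_h$. Pesin's formula gives positive entropy. ∎

## 3. A homoclinic arc

**Proposition 4.** *Every table is a $C^\infty$ limit of tables $h$ with the following properties. The map $T_h$ has a hyperbolic periodic orbit $\mathcal O$ with positive multipliers. Its stable and unstable manifolds share an open arc $\Sigma$ on which the impact point is a coordinate. For some $z_*\in\Sigma$, the impact point $\psi_*$ of $z_*$ is not in the closure of the set of impact points of $T_h^nz_*$, $n\ne0$.*

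*Proof.* We may start from a table $h_0$ as in (A). Its periodic polygons form an invariant circle $\Gamma$. Near $\Gamma$ choose symplectic coordinates $(x,y)$ in which $x$ is the parameter of the impact point and $\Gamma=\{y=0\}$. Then $T_{h_0}(x,0)=(x+1,0)$. The twist property and preservation of area give
$$T_{h_0}^q(x,y)=\big(x+a(x)y+O(y^2),\ y-\tfrac12a'(x)y^2+O(y^3)\big),$$
where $a$ is $1$-periodic and nowhere zero.

*Step 1: a pendulum.* Define $v$ by $2v\sin\delta=\frac1{2q}a(x)\sin^2\pi x$ on $\Gamma$. Put $h_\epsilon=h_0+\epsilon^2v$ and $T_\epsilon=T_{h_\epsilon}$. By (3), in the coordinates $(x,Y)=(x,y/\epsilon)$,
$$T_\epsilon^q=\mathrm{id}+\epsilon\,\Xi+O(\epsilon^2),\qquad \Xi=(K_Y,-K_x),\qquad K=\tfrac12a(x)(Y^2-\sin^2\pi x),$$
in $C^\infty$ on compact sets. The field $\Xi$ has saddles at $(j,0)$. It has a connection $Y=\operatorname{sign}(a)\sin\pi x$ from $(0,0)$ to $(1,0)$.

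The implicit function theorem, applied to $(T_\epsilon^q-\mathrm{id})/\epsilon$, gives hyperbolic fixed points $O_j$ near $(j,0)$ with positive multipliers. By uniqueness, $T_\epsilon O_j=O_{j+1}$.

The maps $(T_\epsilon^q)^{\lfloor1/\epsilon\rfloor}$ converge in $C^\infty$ on compact sets to the time-one map of $\Xi$, so compact pieces of the invariant manifolds converge too. Thus $W^u(O_0)$ up to $x=\frac34$ is a graph $y=g^u(x)$, and $W^s(O_1)$ from $x=\frac14$ on is a graph $y=g^s(x)$. Both functions are $O(\epsilon)$ in $C^\infty$. The map $T_\epsilon^q$ moves points of these graphs to the right. Over $[\frac14,\frac34]$ the displacement lies between $c\epsilon$ and $C\epsilon$.

*Step 2: the splitting is $O(\epsilon^\infty)$.* Suppose the two graphs are disjoint. Let $\gamma$ be the path from $O_0$ to $O_1$ that follows $g^u$, then a vertical segment $e$ at $x=\frac12$, then $g^s$. Its endpoints lie on one periodic orbit, so (2) gives
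$$\int_{T_\epsilon^q\gamma}p\,d\varphi=\int_\gamma p\,d\varphi.$$
But $T_\epsilon^q\gamma-\gamma$ is a small simple closed curve, made of $e$, $T_\epsilon^qe$ and an arc of each graph. It encloses positive area, a contradiction.

So the graphs meet. The orbit of an intersection point gives zeros of $g^u-g^s$ throughout $[\frac14,\frac34]$, with gaps at most $C\epsilon$. All derivatives of $g^u-g^s$ are bounded. Repeated use of Rolle's theorem shows that each derivative is $O(\epsilon^n)$ for every $n$. We write $g^u-g^s=O(\epsilon^\infty)$.

*Step 3: correcting one mirror.* Choose an intersection point $z_*$ with $x$ near $\frac12$, and let $\psi_*$ be its impact point for $h_\epsilon$. All other impact points of its orbit are at distance at least $c'\epsilon$ from $\psi_*$. For iterates divisible by $q$ this follows from the monotone motion along the graphs. The other iterates have $x$ within $o(1)$ of $[1,q]$.

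In (1), replace $(h,h')$ by $(h_\epsilon+u,h_\epsilon'+u')$, treating $u,u'$ as independent small numbers. Determine $\delta=\delta(\psi,u,u')$ by requiring that $\iota^-$ lie on the graph of $g^u$. Let $\mathcal D_\epsilon(\psi,u,u')$ be the value of $y-g^s(x)$ at $T_\epsilon^{-1}\iota^+$.

As $\epsilon\to0$, these functions converge in $C^\infty$ to the corresponding function $\mathcal D_0$ for $h_0$ and $\Gamma$. By (3),
$$\partial_{u'}\mathcal D_0(\psi,0,0)=2\sin\delta\;d\psi/dx\ne0.$$
By Step 2, $\mathcal D_\epsilon(\cdot,0,0)=O(\epsilon^\infty)$. So $\mathcal D_\epsilon=0$ is a regular first-order differential equation. Its solution with $u(\psi_*)=0$ satisfies $u'(\psi_*)=0$, and it is $O(\epsilon^\infty)$ with all derivatives on an interval of fixed length.

Multiply $u$ by a cutoff equal to $1$ for $|\psi-\psi_*|\le\epsilon^2$ and supported in $|\psi-\psi_*|\le2\epsilon^2$. The product is still $O(\epsilon^\infty)$. Add it to $h_\epsilon$. The new table reflects a short arc of the unstable manifold at $z_*$ into the stable manifold. All earlier and later reflections of this arc are unchanged. ∎

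## 4. Rescaling to Hénon-like maps

For a function $V$ of one variable put
$$\mathcal H_V(X,Y)=(Y+V'(X),\,-X).$$
For a map $E$ of four variables put $E[V](X,Y)=E(X,Y,V(X),V'(X))$. Define
$$E^-_\infty(X,Y,v_0,v_1)=(X,Y),\qquad E^+_\infty(X,Y,v_0,v_1)=(Y+v_1,-X).$$
Then $E_\infty^+[V]\circ E_\infty^-[V]^{-1}=\mathcal H_V$.

**Proposition 5.** *Let $h$ be as in Proposition 4. There are $\lambda\in(0,1)$, an interval $J$ around $\psi_*$, and $u_0,u_1\in C_c^\infty(J)$ such that the functions*
$$h_{k,V}(\psi)=h(\psi)+\lambda^k\Big(u_0(\psi)+k^{-2}u_1(\psi)\,V\big(k(\psi-\psi_*)\big)\Big)\tag{4}$$
*have the following property. There are integers $N_k$, charts $\Theta_k$ with constant Jacobian whose domains exhaust $\mathbb R^2$, and smooth maps $E_k^\pm$ converging to $E^\pm_\infty$ in $C^\infty$ on compact subsets of $\mathbb R^4$, such that*
$$T_{h_{k,V}}^{N_k}\big(\Theta_kE_k^-[V](X,Y)\big)=\Theta_kE_k^+[V](X,Y).$$
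*This holds for all large $k$, uniformly for $(X,Y)$ in a compact set and $V$ in a $C^2$-bounded set. The first of the $N_k$ impact points is $\psi_*+X/k$, and the others lie outside $J$.*

*Proof.* Write $T=T_h$. Choose $J$ at positive distance from the other impact points of the orbit of $z_*$. Near $z_*$ take symplectic coordinates $(x,y)$ with $x=\psi-\psi_*$ and $\Sigma=\{y=0\}$.

*Step 1: the passage near $\mathcal O$.* Let $q$ be the period of $\mathcal O$. Use the coordinates (B) for $T^q$ in a square centred at a point of $\mathcal O$. Choose $n_\pm>0$ so that $T^{n_+}z_*$ and $T^{-n_-}z_*$ lie on the stable and unstable axes of this square. Since $T$ is symplectic,
$$T^{n_+}(x,y)=\Big(\xi_0(x)+O(y),\ \frac{y}{\xi_0'(x)}+O(y^2)\Big),$$
$$T^{-n_-}(x,y)=\Big(\frac{-y}{\zeta_0'(x)}+O(y^2),\ \zeta_0(x)+O(y)\Big),$$
where $\xi_0,\zeta_0$ are local diffeomorphisms.

Put $N_k=n_++qk+n_-$ and $y=\lambda^k\hat y$. For bounded $\hat y$ we have $\xi\zeta=O(\lambda^k)$, so $\mu(\xi\zeta)^k=\lambda^k(1+O(k\lambda^k))$. Hence in the coordinates $(x,\hat y)$ we have $T^{N_k}=\mathcal R+O(k\lambda^k)$, with all derivatives, where
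$$\mathcal R(x,\hat y)=\big(\bar x,\,-\xi_0(x)\zeta_0'(\bar x)\big),\qquad \bar x=\zeta_0^{-1}\big(\hat y/\xi_0'(x)\big).$$
This holds near $(0,y_+)$, where $y_+=\xi_0'(0)\zeta_0(0)$. Write $\mathcal R(0,y_+)=(0,y_-)$, and note that $\partial\bar x/\partial\hat y\ne0$. The intermediate iterates stay near the closure of $\{T^nz_*:n\neq0\}$, so their impact points avoid $J$.

*Step 2: one perturbed reflection.* Let $w(x)=2\sin\delta$ along $\Sigma$, and let $u=\lambda^kU/w$ be supported in $J$. Consider the two maps
$$\iota^-_{h+u}(\iota_h^-)^{-1}\qquad\text{and}\qquad T^{-1}\iota^+_{h+u}(\iota_h^-)^{-1}.$$
The first gives a line whose impact point for $h+u$ is $\psi_*+x$. The map $T^{-1}T_{h+u}$ carries this line to the one given by the second.

By (1), both maps are smooth functions of $(x,y,u(x),u'(x))$, equal to $(x,y)$ when $u=u'=0$. In the coordinates $(x,\hat y)$ they are therefore
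$$(x,\hat y+\eta^\mp)+O(\lambda^k),$$
where $\eta^\mp$ are linear in $(U(x),U'(x))$ with coefficients depending only on $x$. By (3), $\eta^+-\eta^-=U'(x)$.

Replace the parameter $\hat y$ by $\hat y-\eta^-$. When $(x,\hat y+U'(x))$ is near $(0,y_+)$, Step 1 shows that $T_{h+u}^{N_k}$ maps
$$(x,\hat y)+O(\lambda^k)\quad\text{to}\quad \mathcal R\big(x,\hat y+U'(x)\big)+O(k\lambda^k).\tag{5}$$
The errors are smooth functions of the four variables $(x,\hat y,U(x),U'(x))$, and the bounds hold with all derivatives on compact sets.

*Step 3: zooming in.* Fix $U_0$, supported near $0$, with $U_0'(0)=y_+-y_-$. Then $(0,y_-)$ is a fixed point of $\mathcal R(x,\hat y+U_0'(x))$. Since $\partial\bar x/\partial\hat y\ne0$, we can choose $U_0''(0)$ so that the derivative $M_0$ at this point has trace zero. Then $M_0^2=-I$.

The linear forms $dx$ and $dx\circ M_0$ are coordinates in which $M_0$ becomes $\mathcal H_0$. The inverse coordinate change has the form $(X,Y)\mapsto(X,\beta_1X+\beta_2Y)$ with $\beta_2\ne0$. Define $\Theta_k$ and $U$ by
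$$x=X/k,\qquad \hat y=y_-+(\beta_1X+\beta_2Y)/k,\qquad U(x)=U_0(x)+\beta_2k^{-2}V(kx).$$
This perturbation has the form (4). In the new coordinates, the two expressions in (5) are $E_\infty^\mp[V]$ up to errors $O(1/k)+O(k^2\lambda^k)$. These expressions define $E_k^\mp$. ∎

## 5. Making circles invariant

A perturbation of a mirror acts on a whole strip in phase space. That strip crosses a closed curve more than once, so it cannot correct one arc alone. We arrange that one crossing is much faster than the others. The unwanted effects are then small in high derivatives.

### 5.1. A class of linear operators

Parametrize each circle of $\Lambda$ by $s\in\mathbb R/\mathbb Z$. Let $\Pi$ subtract from a function its mean on each circle, and put $\mathcal F=\Pi C^\infty(\Lambda)$. On $\mathcal F$, the norms $|g|_l=\sup|g^{(l)}|$ are nondecreasing in $l$, and differentiation has an inverse $\partial^{-1}$.

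Let $\mathcal X$ be a finite disjoint union of parametrized circles. We consider operators $L:C^\infty(\mathcal X)\to C^\infty(\Lambda)$ given by finite sums
$$Lv=\sum_n\big(a_n\cdot v'\circ\pi_n+b_n\cdot v\circ\pi_n\big).\tag{6}$$
The *coefficients* $\mathbf c=(a_n,b_n,\pi_n)_n$ are smooth, with $a_n,b_n:\Lambda\to\mathbb R$ and $\pi_n:\Lambda\to\mathcal X$.

A *parametrix* for $L$ consists of the following data, subject to (P1) and (P2) below:

- an integer $r\ge1$;
- for each $j$ in a subset of the indices, a closed arc $A_j\subset\Lambda$ embedded by $\pi_j$, a compact interval $I_j\subset\operatorname{int}\pi_j(A_j)$, and a function $\chi_j\in C_c^\infty(\operatorname{int}I_j)$;
- a linear map $Q^0:\mathcal F\to C^\infty(\mathcal X)$ that depends on only finitely many Fourier coefficients.

**(P1)** If $\pi_n(s)\in I_j$, then $n=j$, and either $s\in A_j$ or $|\pi_j'(s)|<\frac14\min_{A_j}|\pi_j'|$.

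In particular the $I_j$ are disjoint. Near $\pi_j^{-1}(I_j)$ put $\phi_j=(\pi_j|_{A_j})^{-1}\circ\pi_j$. This is the identity on $A_j$, and $|\phi_j'|<\frac14$ elsewhere. Define
$$c_j=\frac{a_j\cdot\chi_j\circ\pi_j}{\pi_j'\circ\phi_j},$$
extended by zero to $\Lambda$.

**(P2)** $\quad\theta:=\sup\big|1-\sum_j1_{A_j}c_j\big|+4^{-r}\sum_j\sup|c_j|<0.01$.

Set
$$Qg=\sum_j\chi_j\cdot(\partial^{-1}g)\circ(\pi_j|_{A_j})^{-1}+Q^0g,\qquad R=\Pi LQ-I.$$
The *error* of the parametrix is the operator norm $\|R\|$ on $(\mathcal F,|\cdot|_r)$.

A direct computation gives
$$LQg=\sum_j\big(c_j\cdot g\circ\phi_j+\tilde c_j\cdot(\partial^{-1}g)\circ\phi_j\big)+LQ^0g,\tag{7}$$
where $\tilde c_j=a_j\,\chi_j'\circ\pi_j+b_j\,\chi_j\circ\pi_j$. For $l\ge r$, the terms of $(Rg)^{(l)}$ that contain $g^{(l)}$ are
$$\sum_jc_j\,(\phi_j')^l\,g^{(l)}\circ\phi_j-g^{(l)}.\tag{8}$$
Their sum is bounded by $\theta|g|_l$. In particular,
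$$|Rg|_r\le\theta|g|_r+C|g|_{r-1}.$$

Let $P$ denote a Fejér mean of high order. It has finite rank and norm at most $1$, and $|(I-P)g|_{r-1}\le o(1)|g|_r$ as the order grows. So for a suitable $P$,
$$\|R(I-P)\|<0.025.\tag{9}$$

**Lemma 6.** *Suppose $L$ has a parametrix with error less than $\beta\le0.06$. For all coefficients in some $C^{r+2}$ neighbourhood of $\mathbf c$, the same data form a parametrix with error less than $\beta+0.03$. On this neighbourhood, $Q(I+R)^{-1}$ is a smooth tame family of right inverses of $\Pi L$.*

*Proof.* Conditions (P1) and (P2) are open, by compactness. Estimate (9) holds with a single $P$ on a neighbourhood. The operator $RP$ has finite rank and depends continuously on $\mathbf c$ in norm. Writing $R=R(I-P)+RP$ proves the first assertion.

Differentiate (7) $l\ge r$ times. For $0\le i<l$, the coefficient of $g^{(i)}\circ\phi_j$ is bounded by $C_l(1+\|\mathbf c\|_{C^{l-i+1}})$. Apart from these terms and (8), what remains is bounded by $C_l(1+\|\mathbf c\|_{C^{l+1}})|g|_0$. Interpolation and Young's inequality give, for each $\eta>0$,
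$$|g|_i\,(1+\|\mathbf c\|_{C^{l-i+1}})\le\eta|g|_l+C_{l,\eta}(1+\|\mathbf c\|_{C^{l+1}})|g|_0.$$
Hence
$$|Rg|_l\le\tfrac12|g|_l+C_l(1+\|\mathbf c\|_{C^{l+1}})|g|_r.$$
Since $|R^nf|_r\le10^{-n}|f|_r$, the series $\sum(-R)^nf$ converges locally uniformly in every norm, and
$$|(I+R)^{-1}f|_l\le2|f|_l+C_l'(1+\|\mathbf c\|_{C^{l+1}})|f|_r.$$
So the family of inverses is continuous and tame. By (D) it is smooth tame, as is $Q$. ∎

### 5.2. Choosing the projections

Let $U=(U_1,\dots,U_m)$ be periodic functions of one variable, with a large common period. We regard $U$ as one function on a disjoint union $\mathcal X$ of $m$ circles.

**Lemma 7.** *There are symplectic diffeomorphisms $\Phi_1,\dots,\Phi_m$ of $\mathbb R^2$ such that the operator*
$$L^0U=\sum_j(U_j\circ\pi_j)',\qquad \pi_j=X\circ\Phi_j|_\Lambda,$$
*has a parametrix with error less than $0.03$.*

*Proof.* Near $\Lambda$ take symplectic coordinates $(s,y)$ with $\Lambda=\{y=0\}$. Fix $s_0\in\Lambda$. Choose a rotation $\varrho$ such that $X\circ\varrho$ embeds an arc $A^0$ around $s_0$. Cut off the Hamiltonian $-(s-s_0)y$ near $s_0$. Its flow $f^t$ preserves $\Lambda$, fixes $s_0$ and a neighbourhood of $\Lambda\setminus A^0$, and expands $\Lambda$ at $s_0$ by $e^t$.

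Put $\Phi=\varrho f^t$ and $\pi=X\circ\Phi|_\Lambda$. Then $\pi$ embeds $A^0$, and outside $A^0$ it does not depend on $t$. For large $t$ and a short arc $A$ around $s_0$, the inequality in (P1) holds for any compact interval $I\subset\operatorname{int}\pi(A)$ around $\pi(s_0)$.

Cover $\Lambda$ by finitely many of the arcs $A\cap\pi^{-1}(\operatorname{int}I)$. A partition of unity gives functions $\chi_j$ with $\sum_j1_{A_j}\,\chi_j\circ\pi_j=1$. Different $\pi_j$ take values in different components of $\mathcal X$, so (P1) holds. Since $a_j=\pi_j'$, the first term of $\theta$ vanishes, and (P2) holds for large $r$.

Let $R_1$ be the remainder for $Q^0=0$, and choose $P$ as in (9). We cancel $R_1P$ by adding finitely many more projections.

Given $g\in\mathcal F$, extend $\partial^{-1}g$ to $G\in C_c^\infty(\mathbb R^2)$. For large $b$ put $\pi=X+G/b$, so that $(\pi,Y)$ are global coordinates on the plane. Write $dX\wedge dY=\varkappa(\pi,Y)\,d\pi\wedge dY$. Then
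$$\Phi=\Big(\pi,\ \int_0^Y\varkappa(\pi,t)\,dt\Big)$$
is a symplectic diffeomorphism. On $\Lambda$ we have $g=(b\pi-bX)'$. So adding $\Phi$ and the identity to our list puts $g$ in the range of $L^0$.

Do this for a basis of the range of $R_1P$. This does not change $R_1$, and it lets us choose $Q^0$ with $L^0Q^0=-R_1P$. The new remainder is $R_1(I-P)$. ∎

### 5.3. The nonlinear problem

Put $\Phi_{m+1}=\mathrm{id}$ and
$$G_0^0=\Phi_1F_0,\qquad G_j^0=\Phi_{j+1}\Phi_j^{-1}\mathcal H_0^{-1}\quad(1\le j\le m).$$
Let $B$ be a closed disc about the origin whose interior contains $\mathbb D$ and all the sets $\Phi_jF_0(\mathbb D)$. Let $\hat B\subset\mathbb R^4$ be a closed ball containing $B\times[-1,1]^2$.

Consider tuples
$$\mathbf e=(G_0,\dots,G_m,E_1^\pm,\dots,E_m^\pm),\qquad G_j\in C^\infty(B,\mathbb R^2),\quad E_j^\pm\in C^\infty(\hat B,\mathbb R^2).$$
No symplectic condition is imposed, so they form a tame space. Let $\mathbf e_0$ be the tuple with $G_j=G_j^0$ and $E_j^\pm=E_\infty^\pm$. For $(\mathbf e,U)$ near $(\mathbf e_0,0)$ define, on $\mathbb D$,
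$$F[\mathbf e,U]=G_mK_mG_{m-1}\cdots K_1G_0,\qquad K_j=E_j^+[U_j]\circ E_j^-[U_j]^{-1}.$$
Then $F[\mathbf e_0,U]$ is $F_0$ followed by the time-one maps of the Hamiltonians $U_j\circ X\circ\Phi_j$. In particular $F[\mathbf e_0,0]=F_0$.

The image $F[\mathbf e,U](\Lambda)$ is a graph $y=\mathcal P(\mathbf e,U)(s)$.

**Proposition 8.** *For every neighbourhood $\mathcal U$ of $0$ in $C^\infty(\mathcal X)$ there is a neighbourhood $\mathcal N$ of $\mathbf e_0$ with the following property. For each $\mathbf e\in\mathcal N$ there is $U\in\mathcal U$ such that $\Pi\mathcal P(\mathbf e,U)=0$ and $D_U\mathcal P(\mathbf e,U)$ has a parametrix with error less than $0.06$.*

*Proof.* The map $\mathcal P$ is built from differentiation, composition and inversion, so it is smooth tame.

Follow the trajectory that ends at the point of the graph over $s$. It uses $U_j$ only through $U_j$ and $U_j'$ at one argument, which we call $\pi_j(s)$. By the chain rule, $D_U\mathcal P$ has the form (6), with coefficients that are smooth tame functions of $(\mathbf e,U)$. At $(\mathbf e_0,0)$ it equals $L^0$.

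By Lemmas 6 and 7, near $(\mathbf e_0,0)$ the operator $D_U\mathcal P$ has a parametrix with error less than $0.06$, and $\Pi D_U\mathcal P$ has a smooth tame family of right inverses. So does the derivative of the triangular map $(\mathbf e,U)\mapsto(\mathbf e,\Pi\mathcal P(\mathbf e,U))$. Apply (D) to this map on a small neighbourhood of $(\mathbf e_0,0)$. ∎

## 6. Theorem 2 with a smooth table

We may assume that $\ell\ge2$ and, by Proposition 4, that the given table is a table $h$ as in Proposition 5. Choose $\mathcal U$ and an open set $\mathcal N$ as in Proposition 8. Take them so small that $\|U\|_{C^\ell}\le1$ and $F[\mathbf e,U]$ is $\varepsilon/2$-close to $F_0$ in $C^\ell$.

**A word of Hénon-like maps.** Since $\mathcal H_0^4=\mathrm{id}$, every shear in (C) is a composition of maps $\mathcal H_V$. Replace each $G_j^0$ by such a composition $W_j$, so close on $B$ that the resulting tuple $\mathbf e_\infty$ lies in $\mathcal N$. Then
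$$F[\mathbf e_\infty,U]=\mathcal H_{V_M}\cdots\mathcal H_{V_1}.$$
Here $m$ of the functions $V_i$ are the $U_j$, and the others are fixed.

**Placing the letters in disjoint windows.** Choose $\Delta$ larger than $|X|$ on $B$ and on the images of $B$ under all initial subwords of the $W_j$. Put $x_i=3\Delta i$ for $1\le i\le M$, read indices cyclically, and put $t_i=(x_i,-x_{i-1})$. Using fixed cutoffs, define $V\in C_c^\infty(\mathbb R)$, affine in $U$, so that
$$V(x_i+X)=V_i(X)+(x_{i-1}+x_{i+1})X\qquad(|X|\le\Delta).$$
For $z=(X,Y)$ with $|X|\le\Delta$ this gives
$$\mathcal H_V(z+t_i)=\mathcal H_{V_i}(z)+t_{i+1}.\tag{10}$$

**Passing to the billiard.** Apply Proposition 5 to $V$. Put $\Theta(z)=\Theta_k(z+t_1)$ and $N=MN_k$. Then $\Theta^{-1}T_{h_{k,V}}^N\Theta$ is the composition of the $M$ maps
$$z\mapsto E_k^+[V]\circ E_k^-[V]^{-1}(z+t_i)-t_{i+1}.$$
For large $k$, the $i$-th map uses $V$ only on the $i$-th window $x_i+[-\Delta,\Delta]$.

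The factors belonging to $W_j$ compose to a map that is independent of $U$. By (10) it converges to $W_j$ on $B$. The factor belonging to $U_j$ has the form $E^+[U_j]\circ E^-[U_j]^{-1}$. Here $E^\pm$ are obtained from $E_k^\pm$ by fixed affine changes of variables, and they converge to $E_\infty^\pm$. Therefore
$$\Theta^{-1}T_{h_{k,V}}^N\Theta=F[\mathbf e_k,U],$$
where $\mathbf e_k$ is independent of $U$ and $\mathbf e_k\to\mathbf e_\infty$.

For large $k$ we have $\mathbf e_k\in\mathcal N$. Take $U$ from Proposition 8 and put $h_*=h_{k,V}$. The $C^\ell$ norm of $V$ is bounded independently of $k$, so (4) gives
$$\|h_*-h\|_{C^\ell}=O(k^\ell\lambda^k).$$
Fix $k$ so large that this is less than $\varepsilon/2$.

The map $\Theta^{-1}T_{h_*}^N\Theta$ sends each circle of $\Lambda$ to a parallel circle $y=\text{const}$. It preserves enclosed area, so each constant is zero. This proves Theorem 2 with a smooth table $h_*$.

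**The linearization at $h_*$.** For a table near $h_*$, write the image of $\Lambda$ as a graph in the same chart. Let $L_*:C^\infty(\mathbb T)\to C^\infty(\Lambda)$ be the derivative of this graph with respect to the support function, at $h_*$. By (1), $L_*$ has the form (6), where $\pi_1(s),\dots,\pi_N(s)$ are the impact points of the orbit segment ending at $s$.

A variation of $U_j$ changes the support function by that variation, affinely transplanted to its window and multiplied by a fixed smooth weight. Transplant the parametrix of Proposition 8 in the same way, absorbing the weight into $\chi_j$. Each window is visited at only one of the $N$ reflections, so (P1) holds. The functions $c_j,\phi_j$ and the remainder $R$ are unchanged. Hence:
$$L_*\text{ has a parametrix with error less than }0.06.\tag{11}$$

## 7. Making the table analytic

From now on $h_*$, $N$, $\Theta$ and the parametrix (11), including $r$, are fixed. Constants may depend on them. Let $\Lambda_\tau$ be the union of the complex strips $|\operatorname{Im}s|<\tau$ around the circles of $\Lambda$. All holomorphic functions below are real on the real axis.

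### 7.1. A holomorphic right inverse

**Lemma 9.** *Fix $B_0>0$. There are $c,C>0$ such that the following holds for all small $\sigma$ and all $\tau\in[\sigma/2,\sigma]$. Let $L$ have the form (6), with coefficients that are holomorphic on $\Lambda_\tau$ and bounded there by $B_0$ together with $r+4$ derivatives. Assume that on $\Lambda$ they lie in a sufficiently small fixed $C^{r+2}$ neighbourhood of the coefficients of $L_*$. Then there is an open set $D\subset\mathbb C/2\pi\mathbb Z$ such that:*

**(a)** *$D$ contains the strip $|\operatorname{Im}z|<c\sigma$. For $0<d<\tau$, it contains the disc of radius $cd$ about $\pi_n(s)$, for every $n$ and every $s\in\Lambda_{\tau-d}$.*

**(b)** *Let $g\in\mathcal F$ be holomorphic on $\Lambda_\tau$ with $\|g\|:=\sup_{\Lambda_\tau}|g^{(r+1)}|<\infty$. Then there is a holomorphic $v$ on $D$ with $\Pi Lv=g$ and $\sup_D|v|\le C\|g\|$.*

*Proof.* By Lemma 6, the data of (11) form a parametrix for $L$ on the real axis with error less than $0.09$. Condition (P1) also holds for slightly larger intervals $I_j$. Below, $o(1)$ refers to $\sigma\to0$ and is uniform in $\tau$ and $L$.

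*Step 1: the domain.* We have $\pi_n(s+it)=\pi_n(s)+it\pi_n'(s)+O(t^2)$. On the rectangle
$$\mathcal A_j=\{s\in\Lambda_\tau:\operatorname{Re}s\in A_j\},$$
the real part of $\pi_j'$ has constant sign and is bounded away from zero. So $\pi_j$ is uniformly bi-Lipschitz there. The part of its image lying over $I_j$ has the form $|\operatorname{Im}z|<\rho_j(\operatorname{Re}z)$, where $\rho_j$ is continuous and
$$\rho_j=\tau\,|\pi_j'|\circ(\pi_j|_{A_j})^{-1}+O(\sigma^2).$$
Fix $K$ larger than $2+2\max_n\sup|\pi_n'|$. Put $\rho=\rho_j$ on $I_j$ and $\rho=K\sigma$ elsewhere, and let
$$D=\{z:|\operatorname{Im}z|<\rho(\operatorname{Re}z)\}.$$
This is an open annulus that retracts vertically onto $\mathbb T$. It contains a strip $|\operatorname{Im}z|<c\sigma$.

Let $z$ lie in one of the discs in (a), with $c$ small. Then $|\operatorname{Im}z|<K\sigma$, so we need only consider the case $\operatorname{Re}z\in I_j$. By (P1), $n=j$, and there are two possibilities.

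- If $\operatorname{Re}s\in A_j$, then $\operatorname{Re}s$ is at a definite distance from the ends of $A_j$. The bi-Lipschitz bound gives $z\in\pi_j(\mathcal A_j)$.
- Otherwise $|\operatorname{Im}z|\le\frac14\tau\min_{A_j}|\pi_j'|+c\sigma+O(\sigma^2)$, which is less than $\rho_j(\operatorname{Re}z)$.

This proves (a).

*Step 2: a holomorphic substitute for $Qg$.* We have $|g|_r\le\|g\|$. Integration along vertical segments bounds $\partial^{-1}g,g,\dots,g^{(r)}$ on $\Lambda_\tau$ by $C(|g|_r+\sigma\|g\|)$.

Let $H_j=(\partial^{-1}g)\circ(\pi_j|_{\mathcal A_j})^{-1}$. On $\mathbb T$, Leibniz' rule gives
$$(Qg)^{(r+2)}=\sum_j\chi_jH_j^{(r+2)}+f_0,\qquad |f_0|\le C|g|_r,\quad |f_0'|\le C\|g\|.$$
Extend this function to $D$ by
$$w(z)=\sum_j\chi_j(\operatorname{Re}z)\,H_j^{(r+2)}(z)+f_0(\operatorname{Re}z).$$
Since $H_j$ is holomorphic, $|\bar\partial w|\le C\|g\|$. The function
$$f(z)=w(z)-\frac1{2\pi}\int_D\cot\frac{z-\zeta}2\;\bar\partial w(\zeta)\,d\mathrm{Area}(\zeta)$$
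is holomorphic on $D$ and real on $\mathbb T$. Because $D$ has width $O(\sigma)$,
$$\sup_D|f-w|\le C\sigma|\log\sigma|\,\|g\|=o(1)\|g\|.$$

The function $w$ has mean zero on $\mathbb T$, so the mean $\langle f\rangle$ is $o(1)\|g\|$. Define $\hat Qg$ to be the holomorphic function $v$ on $D$ with $v^{(r+2)}=f-\langle f\rangle$ and $\langle v\rangle=\langle Qg\rangle$. Then
$$\|v-Qg\|_{C^{r+2}(\mathbb T)}+\sup_D|v^{(r+2)}-w|=o(1)\|g\|.\tag{12}$$
Integrating vertically, we also get
$$\sup_D|v^{(i)}|\le C|g|_r+o(1)\|g\|\qquad(0\le i\le r+1).\tag{13}$$

*Step 3: contraction.* Put $\hat R=\Pi L\hat Q-I$. By (a), $\hat Rg$ is holomorphic on all of $\Lambda_\tau$. On the real axis, (12) gives
$$|\hat Rg|_r\le0.09\,|g|_r+o(1)\|g\|.$$
On $\Lambda_\tau$, (12) and (13) give
$$(\hat Rg)^{(r+1)}=\sum_na_n(\pi_n')^{r+1}\,w\circ\pi_n-g^{(r+1)}+O(|g|_r)+o(1)\|g\|.$$
Insert the definition of $w$ and use (P1). Up to errors of the same size, the sum equals
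$$\sum_j\frac{a_j\,\chi_j(\operatorname{Re}\pi_j)}{\pi_j'\circ\phi_j}\,(\phi_j')^{r+1}\,g^{(r+1)}\circ\phi_j,\qquad \phi_j=(\pi_j|_{\mathcal A_j})^{-1}\circ\pi_j.$$
The maps $\phi_j$ take values in $\Lambda_\tau$ and are the identity on $\mathcal A_j$. The coefficients differ by $O(\sigma)$ from their values at $\operatorname{Re}s$. As in (8), we obtain
$$\|\hat Rg\|\le(0.01+o(1))\|g\|+C_0|g|_r.$$

For small $\sigma$, the two estimates show that $\hat R$ has norm at most $\frac12$ for the complete norm $\|g\|+4C_0|g|_r$. The function $v=\hat Q(I+\hat R)^{-1}g$ satisfies (b). ∎

### 7.2. Newton's method

Increase $\ell$ so that $\ell\ge r+10$. In the coordinates $(\varphi,p)$, let $\gamma(s)$ parametrize the invariant circles $\Theta(\Lambda)$. Let $\mathbf n(s)$ be the image under $D\Theta$ of the transverse vector $\partial_y$.

For each $s$, consider the following equations in the unknown $Z=(t,y,\psi_1,\delta_1,\dots,\psi_N,\delta_N)$:
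$$\begin{aligned}
\iota_h^-(\psi_1,\delta_1)&=\gamma(t),\\
\iota_h^-(\psi_{n+1},\delta_{n+1})&=\iota_h^+(\psi_n,\delta_n)\qquad(1\le n<N),\\
\iota_h^+(\psi_N,\delta_N)&=\gamma(s)+y\,\mathbf n(s).
\end{aligned}\tag{14}$$
For $h=h_*$ there is a smooth solution $Z_*(s)$ with $y=0$. Its Jacobian in $Z$ is invertible, because $\iota_h^-$ is a local diffeomorphism and $\mathbf n$ is transverse to the invariant circles.

The equations involve $h$ only through $h(\psi_n)$ and $h'(\psi_n)$. So at any nearby solution, the derivative of $y$ with respect to $h$ has the form (6), with $\pi_n=\psi_n$. At $(h_*,Z_*)$ it equals $L_*$.

**The initial approximation.** Replace $h_*,\gamma,\mathbf n$ by their Fourier truncations $h^\sigma,\gamma^\sigma,\mathbf n^\sigma$ at frequency $1/\sigma$. On the real axis the changes are $O(\sigma^\infty)$ with all derivatives. On any strip of width $O(\sigma)$, each derivative of the truncations is bounded independently of $\sigma$.

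For $s\in\Lambda_\sigma$, the point $Z_*(\operatorname{Re}s)$ solves the new equations up to $O(\sigma)$. The implicit function theorem gives a holomorphic solution $Z_0(s)$ within $O(\sigma)$ of it, with uniformly bounded derivatives of every order. Its component $y_0$ is $O(\sigma^\infty)$ on $\Lambda$ with all derivatives. By Taylor's formula,
$$\sup_{\Lambda_\sigma}|y_0|=O(\sigma^\infty).\tag{15}$$
We keep $\gamma^\sigma,\mathbf n^\sigma$ fixed from now on and correct $h^\sigma$.

**The induction.** Put
$$\tau_\nu=\sigma\big(\tfrac12+2^{-\nu-1}\big),\qquad d_\nu=\sigma2^{-\nu-3},\qquad \alpha=r+1+\ell,$$
so that $\tau_{\nu+1}=\tau_\nu-2d_\nu$. We construct functions $h_\nu=h^\sigma+v_0+\dots+v_{\nu-1}$ and holomorphic solutions $Z_\nu$ of (14) on $\Lambda_{\tau_\nu}$ such that:

1. $h_\nu$ is holomorphic on the strip $|\operatorname{Im}z|<c\sigma/2$ and on the discs of radius $cd_\nu/2$ about the impact points of $Z_\nu(s)$, for $s\in\Lambda_{\tau_\nu}$.
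2. The $C^\ell$ norm of $h_\nu-h^\sigma$ on these sets, and $\sup|Z_\nu-Z_0|$, are at most $\sum_{i<\nu}d_i^2$.
3. $|\Pi y_\nu|\le d_\nu^{2\alpha+1}$ on $\Lambda_{\tau_\nu}$.

For small $\sigma$ these hold at $\nu=0$, by (15). Assume they hold at $\nu$. The Jacobian of (14) is then within $O(\sigma)$ of the one at $(h_*,Z_*(\operatorname{Re}s))$. Implicit differentiation shows that the linearization $L_\nu$ satisfies the hypotheses of Lemma 9, with $B_0$ independent of $\nu$ and $\sigma$. All constants below are also independent of $\nu$ and $\sigma$.

Apply Lemma 9 with $\tau=\tau_\nu-d_\nu$ and $g=-\Pi y_\nu$, and call the solution $v_\nu$. Cauchy's estimate gives $\|g\|\le Cd_\nu^{2\alpha-r}$. By Lemma 9(a) and Cauchy's estimate again, the $C^\ell$ norm of $v_\nu$ is at most
$$\kappa_\nu=Cd_\nu^{\alpha+1}$$
on the strip in item 1, and on the discs in item 1 with $s\in\Lambda_{\tau_{\nu+1}}$.

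For each such $s$, apply the finite-dimensional implicit function theorem to (14) with $h_{\nu+1}=h_\nu+v_\nu$. Since $\kappa_\nu$ is much smaller than $d_\nu$, it gives a solution $Z_{\nu+1}(s)$, holomorphic in $s$, with
$$|Z_{\nu+1}-Z_\nu|\le C\kappa_\nu,\qquad |y_{\nu+1}-y_\nu-L_\nu v_\nu|\le C\kappa_\nu^2.$$
For small $\sigma$, the discs of radius $cd_{\nu+1}/2=cd_\nu/4$ about the new impact points lie in the old discs. So items 1 and 2 hold at $\nu+1$. Item 3 follows from
$$|\Pi y_{\nu+1}|\le Cd_\nu^{2\alpha+2}\le d_{\nu+1}^{2\alpha+1}.$$

**The limit.** The functions $h_\nu$ converge on the strip $|\operatorname{Im}z|<c\sigma/2$ to a holomorphic function $h$. As $\sigma\to0$ we have $\|h-h_*\|_{C^\ell(\mathbb T)}\to0$. So for small $\sigma$, $h$ is a real-analytic table.

On $\Lambda$, the $Z_\nu$ converge to a solution of (14) with $\Pi y=0$. Its component $t(s)$ is continuous and uniformly close to a diffeomorphism of each circle, so it is onto. Hence $T_h^N$ maps each circle of $\gamma^\sigma(\Lambda)$ onto a parallel circle $\gamma^\sigma+y\,\mathbf n^\sigma$ with $y$ constant. The two circles bound discs of equal area, so $y=0$.

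Thus the circles $\Theta^{-1}\gamma^\sigma(\Lambda)$ are invariant under $\Theta^{-1}T_h^N\Theta$. As $\sigma\to0$, they converge to $\Lambda$ in $C^\infty$, and the map converges to $\Theta^{-1}T_{h_*}^N\Theta$ in $C^{\ell-1}$. Since $\ell$ can be taken arbitrarily large in this section, Theorem 2 follows, and with it Theorem 1. ∎
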